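\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cox}{\mathsf{W}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Artin groups and quiver mutation beyond finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

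\begin{document}
\maketitle

\begin{abstract}
We attach a group to a valued quiver by imposing all the braid relations that
are visible in its mutation class, and show that it is an Artin group whenever
the class has an acyclic member. For ordinary quivers in such a class, the
group acts faithfully by spherical twists on the derived category of the
Ginzburg dg-algebra. We also prove that every dual Artin group is canonically
isomorphic to the standard one. These results use a recent theorem of OpenAI
on framed zigzag algebras. Finally, we show that faithfulness does not extend
to all quivers: the relations between spherical twists can depend on the
choice of non-degenerate potential.
\end{abstract}

\tableofcontents

\section{Introduction}

An Artin group is specified by very little data: each pair of generators
satisfies either a braid relation of a prescribed length or no relation at
all. An acyclic quiver provides such data, and it also defines a cluster
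algebra. Cluster theory regards two quivers as equivalent when they are related
by mutations. One would therefore like to recover the Artin group from any
member of the mutation class.

For the Dynkin diagrams of type $ADE$ this was done by Grant and
Marsh~\cite{GM}, following work of Barot and Marsh~\cite{BM} on Coxeter groups.
Their presentation has a commutation or braid relation for each pair of
vertices and a further relation for each chordless cycle. Under mutation at $k$
their generators change by the rule
\begin{equation}\label{e:rule}
s_i'=\begin{cases}s_k^{-1}s_is_k&\text{if }i\to k,\\ s_i&\text{otherwise.}\end{cases}
\end{equation}
We take this rule as our starting point. Our first result covers every acyclic
type, whether finite, affine or wild, and allows skew-symmetrizable exchange
matrices, which we call valued quivers.

\begin{thma}(Theorem~\ref{t:presentation})
Let $Q$ be a valued quiver which is mutation-equivalent to an acyclic valued
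quiver $Q_0$. Let $B_Q$ be the group with a generator $s_i$ for each vertex,
subject to the following relations. For each sequence of mutations of $Q$, let
$(b'_{ij})$ be the resulting matrix and let $s_i'$ be the words obtained by
iterating~\eqref{e:rule}. Whenever $i\ne j$ and $|b'_{ij}b'_{ji}|=0,1,2$ or $3$,
impose the braid relation of length $2,3,4$ or $6$, respectively, between $s'_i$
and $s'_j$.

Then $B_Q$ is isomorphic to the Artin group of $Q_0$. The finitely many
relations coming from any one sequence that ends at an acyclic valued quiver
imply all the others.
\end{thma}

In type $ADE$ the group $B_Q$ is that of~\cite{GM}, with the same generators.
In general it is easily seen to be a quotient of the Artin group. The content
of the theorem is that the rest of the mutation class, which is usually
infinite, contributes no further relation.

Grant and Marsh also showed that their groups act by spherical twists on the
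derived categories of Ginzburg dg-algebras, and they raised the question of
faithfulness. We work over $\C$ and write $\D(Q,W)$ for the finite-dimensional
derived category associated to a quiver with potential $(Q,W)$.

\begin{thmb}(Proposition~\ref{p:action} and Theorem~\ref{t:faithful})
Let $W$ be a non-degenerate potential on a quiver $Q$. Sending $s_i$ to the
spherical twist at the simple module $S_i$ defines a homomorphism
$B_Q\to\Aut\D(Q,W)$. If $Q$ is mutation-equivalent to an acyclic quiver, this
homomorphism is injective.
\end{thmb}

The passage from quivers to valued quivers goes through dual presentations.
A Coxeter element $c$ of a Coxeter group defines a \emph{dual Artin group},
whose generators are the reflections that occur in shortest factorizations of
$c$. It has been conjectured that this is always the Artin group; see
\cite{OB} for the history. We prove the conjecture.

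\begin{thmc}(Theorem~\ref{t:dual})
For every Coxeter system of finite rank and every Coxeter element, the canonical
homomorphism from the Artin group to the dual Artin group is an isomorphism.
\end{thmc}

The group $B_Q$ is defined for every $Q$, so the statement one would most like
is Theorem~B with no hypothesis on the mutation class. That statement is false,
and no other group defined from $Q$ alone can repair it.

\begin{thmd}(Theorem~\ref{t:counter})
Let $Q$ be the quiver of an ideal triangulation of a once-punctured closed
oriented surface of genus at least two. There are non-degenerate potentials
$W_0$ and $W_1$ on $Q$, and a word in the twists at the simple modules, which
acts trivially on $\D(Q,W_1)$ but not on $\D(Q,W_0)$. In particular, $B_Q$ does
not act faithfully on $\D(Q,W_1)$.
\end{thmd}

Theorems A, B and C rest on a theorem from OpenAI's recent preprint on
parabolic subgroups~\cite{OAI}. It says that an Artin group acts freely on the
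orbit of certain framing objects over a particular zigzag algebra. We state it
as Theorem~\ref{t:oai} and do not reprove it. Our work consists in removing the
framing, passing to the $3$-Calabi--Yau setting and to arbitrary numbers of
arrows, and using exceptional sequences to lift reflections to the Artin group.
Theorem~D is independent of~\cite{OAI}.

We close the introduction with the earlier results known to us.
Presentations compatible with mutation were found in all finite types by Haley,
Hemminger, Landesman and Peck~\cite{HHLP}, and for surfaces with boundary by Qiu
and Zhou~\cite{QZ1,QZ2}. Affine Coxeter groups were treated by Felikson and
Tumarkin~\cite{FT}. The idea of building a group from a whole mutation class is
due to King and Qiu~\cite{KQ}; our $B_Q$ is a variant of their cluster braid
group, which Han, He and Qiu~\cite{HHQ} computed in finite Coxeter type.
Faithfulness was proved in type $A$ in~\cite{KS,ST}, in type $ADE$
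in~\cite{BT,QW,NV}, and for unpunctured surfaces, which include affine type $A$,
in~\cite{Qiu}. Theorem~C was known in finite type~\cite{Be,BW}, in affine
type~\cite{MS}, in rank three~\cite{DPS}, for certain combinations of these (due
to Resteghini, see~\cite{OB}), and when all labels are at least four~\cite{OB}.

\section{Presentations of Artin groups}

\subsection{Artin groups}

Let $M=(m_{ij})$ be a Coxeter matrix on a finite set $I$, and write
$\langle a,b\rangle_m$ for the alternating word $abab\cdots$ with $m$ letters.
The \emph{Artin group} $A_M$ has generators $\sigma_i$, for $i\in I$, and relations
$\langle\sigma_i,\sigma_j\rangle_{m_{ij}}=\langle\sigma_j,\sigma_i\rangle_{m_{ij}}$
for all $i\neq j$ with $m_{ij}<\infty$. Its quotient by the relations $\sigma_i^2=1$
is the Coxeter group $\Cox$, in which we denote the image of $\sigma_i$ by $r_i$.

For $J\subseteq I$, let $A_J$ be the subgroup generated by the $\sigma_j$ with
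$j\in J$. Van der Lek~\cite{vdL} proved that $A_J$ is the Artin group of the
submatrix on $J$, and that
\begin{equation}\label{e:vdl}
A_J\cap A_K=A_{J\cap K}.
\end{equation}
It follows from the presentation that, if $m_{xy}=\infty$, then
\begin{equation}\label{e:amalgam}
A_M=A_{I\setminus\{y\}}*_{A_{I\setminus\{x,y\}}}A_{I\setminus\{x\}}.
\end{equation}

\subsection{Mutation of valued quivers}

A \emph{valued quiver} $Q$ is an integer matrix $(b_{ij})_{i,j\in I}$ for which
there are positive integers $d_i$ with $d_ib_{ij}=-d_jb_{ji}$. We write $i\to j$
if $b_{ij}>0$, and call $Q$ \emph{acyclic} if these arrows form no oriented
cycle. A \emph{quiver} is the skew-symmetric case, with $b_{ij}$ arrows from $i$
to $j$ when $b_{ij}>0$. Thus our quivers have no loops or $2$-cycles.

Put $[x]_+=\max(x,0)$. The mutation $\mu_kQ$ has entries $b'_{ij}=-b_{ij}$ if
$k\in\{i,j\}$, and otherwise
\begin{equation}\label{e:mutation}
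b'_{ij}=b_{ij}+[-\varepsilon b_{ik}]_+b_{kj}+b_{ik}[\varepsilon b_{kj}]_+,
\end{equation}
where the two signs $\varepsilon=\pm1$ give the same result. We call $Q$
\emph{mutation-acyclic} if some sequence of mutations makes it acyclic.

The Coxeter matrix of $Q$ has $m_{ij}=2,3,4,6$ when $|b_{ij}b_{ji}|=0,1,2,3$
respectively, and $m_{ij}=\infty$ when $|b_{ij}b_{ji}|\geq4$. We denote its Artin
group by $A_Q$.

\subsection{Groups from mutation classes}

\begin{defn}
Let $g=(g_i)_{i\in I}$ be a tuple of elements of a group. Its mutation $\mu_kg$
with respect to $Q$ is given by rule~\eqref{e:rule}, and is regarded as attached
to $\mu_kQ$. The tuple $g$ is \emph{$Q$-admissible} if it satisfies the defining
relations of $A_Q$. It is \emph{$Q$-stable} if $\mu_{k_l}\cdots\mu_{k_1}g$ is
$\mu_{k_l}\cdots\mu_{k_1}Q$-admissible for all $l\geq0$ and all $k_1,\dots,k_l$.
We define $B_Q$ to be the universal group with a $Q$-stable tuple $(s_i)_{i\in I}$.
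\end{defn}

This is the presentation given in Theorem~A. Mutation of tuples commutes with
group homomorphisms, and in particular with simultaneous conjugation.

\subsection{Mutation of groups}

\begin{prop}\label{p:invariance}
There is an isomorphism $B_{\mu_kQ}\to B_Q$ taking the tuple of generators of
$B_{\mu_kQ}$ to $\mu_k(s_i)$.
\end{prop}

\begin{proof}
For every group, $\mu_k$ is a bijection on its $I$-tuples. By the universal
properties, it suffices to show that $g$ is $Q$-stable if and only if $\mu_kg$ is
$\mu_kQ$-stable. The forward implication is part of the definition. Suppose that
$\mu_kg$ is stable. Then $g_k$ commutes with $g_i$ whenever $b_{ik}=0$, because
these entries are unchanged by $\mu_k$. Each $g_i$ with $b_{ik}\neq0$ is conjugated
in exactly one of two successive mutations at $k$. Hence
$\mu_k\mu_kg=g_k^{-1}gg_k$. This tuple is $Q$-stable, and so $g$ is too.
\end{proof}

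Since stable tuples are admissible, we obtain a surjection
\begin{equation}\label{e:surj}
A_{Q_0}\longrightarrow B_{Q_0}\cong B_Q
\end{equation}
for every $Q_0$ in the mutation class of $Q$.

\begin{rmk}
Let $Q$ be mutation-equivalent to a quiver $Q_0$ of type $ADE$, and let $G_Q$ be the
group of Grant and Marsh. By~\cite[\S2.4]{GM}, mutating the generators of $G_Q$
gives the generators of $G_{\mu_kQ}$. They therefore form a stable tuple, and we
get a map $B_Q\to G_Q$. Its composite with~\eqref{e:surj} is the isomorphism
$A_{Q_0}\cong G_Q$ of~\cite{GM}. So $B_Q=G_Q$, and the cycle relations of~\cite{GM}
are consequences of ours.
\end{rmk}

\begin{ex}\label{ex:wild}
Let $Q$ have seven arrows $1\to2$, two arrows $2\to3$ and four arrows $3\to1$.
No pair of vertices of $Q$ gives a relation. Mutating at $3$ and then at $2$
produces the acyclic quiver with one arrow $1\to2$, two arrows $2\to3$ and two
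arrows $1\to3$. By Theorem~A,
\[
B_Q=\langle s_1,s_2,s_3\mid s_1ys_1=ys_1y\rangle,\qquad y=s_3^{-1}s_2s_3 .
\]
\end{ex}

\section{Actions on categories}

\subsection{Ginzburg dg-algebras and spherical twists}

Let $(Q,W)$ be a quiver with potential over $\C$. It is \emph{non-degenerate} if
no sequence of mutations in the sense of~\cite{DWZ} produces a $2$-cycle. Let
$\Gamma_{Q,W}$ be its completed Ginzburg dg-algebra, and let $\D(Q,W)$ be the
derived category of dg-modules with finite-dimensional total cohomology. We
write $\D(Q)$ when $W=0$, and put $\Hom^*(X,Y)=\bigoplus_n\Hom(X,Y[n])$. We use
four standard facts; the first three are reviewed in~\cite[\S\S4.4--4.6]{GM}.

\begin{itemize}
\item[(G1)] The category $\D(Q,W)$ is $3$-Calabi--Yau~\cite{Ke}. It has a bounded
t-structure whose heart consists of the finite-dimensional nilpotent
representations of $Q$ satisfying the relations $\partial_aW=0$. The simple objects
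$S_i$ are $3$-spherical, and $\dim\Ext^1(S_i,S_j)$ is the number of arrows
$i\to j$~\cite{KY}.

\item[(G2)] A spherical object $X$ defines an autoequivalence $F_X$, with
\[F_XY=\cone(\Hom^*(X,Y)\otimes X\to Y).\]
We have $F_{X[1]}\cong F_X$, $F_XX\cong X[-2]$, and $\Phi F_X\Phi^{-1}\cong F_{\Phi X}$
for an equivalence $\Phi$ given by a dg-bimodule. The twists $F_X$ and $F_Y$ commute
if $\Hom^*(X,Y)=0$, and satisfy the braid relation of length three if this space
is one-dimensional~\cite{ST}. We put $F_i=F_{S_i}$.

\item[(G3)] There is an equivalence $\D(\mu_k(Q,W))\to\D(Q,W)$, given by a
dg-bimodule, which sends $S_k$ to $S_k[1]$ and, for $i\ne k$, sends $S_i$ to the
universal extension of $S_i$ by $S_k$~\cite[Theorem 3.2, Lemma 3.12]{KY}. This
extension is $F_k^{-1}S_i$ if $i\to k$ in $Q$, and is $S_i$ otherwise.

\item[(G4)] If $Q'$ is a full subquiver of $Q$, restriction along the quotient map
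$\Gamma_{Q,W}\to\Gamma_{Q',W|_{Q'}}$ is a fully faithful functor
$\D(Q',W|_{Q'})\to\D(Q,W)$ preserving simple objects. Indeed, the graded spaces
$\Hom^*(S_i,S_j)$ have bases given by the identities and the duals of the generators
of the Ginzburg dg-algebra~\cite[\S2.14]{KY}. So the functor is bijective on these
spaces, and the simple objects generate.
\end{itemize}

Let the free group on the $s_i$ act through $s_i\mapsto F_i$. We say that a word
$g$ \emph{fixes} an object $X$ if $gX\cong X$. The cone formula shows that a fully
faithful exact functor intertwines twists, and hence their inverses, on
isomorphism classes of objects.

\begin{prop}\label{p:action}
If $(Q,W)$ is non-degenerate, then $s_i\mapsto F_i$ defines a homomorphism
$B_Q\to\Aut\D(Q,W)$.
\end{prop}

\begin{proof}
By (G1), the dimension of $\Hom^*(S_i,S_j)$ is $|b_{ij}|$ for $i\neq j$. So the tuple
$(F_i)$ is admissible by (G2). By (G2) and (G3), the tuple $\mu_k(F_i)$ corresponds
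under an equivalence to the tuple of twists for $\mu_k(Q,W)$. This quiver with
potential is again non-degenerate and has quiver $\mu_kQ$. By induction on the
number of mutations, $(F_i)$ is stable.
\end{proof}

This is the argument of~\cite[\S4.6]{GM}; compare also~\cite[\S2]{KQ}.

\subsection{Zigzag algebras and unfolding}

Consider a finite graph without loops, in which multiple edges are allowed. Its
\emph{zigzag algebra} $Z$ has a basis consisting of an idempotent $e_\alpha$ and a
loop $x_\alpha$ for each vertex $\alpha$, and two opposite arrows for each edge. The
product of an arrow starting at $\alpha$ with its opposite is $x_\alpha$. All other
products of arrows and loops are zero. We grade $Z$ by \emph{length}, giving arrows
length one and loops length two. Since $Z\cong Z^{\mathrm{op}}$, we may use right
modules. Put $P_\alpha=e_\alpha Z$. The functors
\[
X\longmapsto\cone(Xe_\alpha\otimes P_\alpha\to X)
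\]
are autoequivalences of the bounded homotopy category of finitely generated graded
projective modules. They define an action of the Artin group of the graph, whose
labels are $2$, $3$ or $\infty$ according as there are no edges, one edge or several
edges~\cite{KS,ST}.

Now let $M$ be any Coxeter matrix on $I$. Put
\[
\Lambda=\prod_{\{i,j\}\,:\,4\leq m_{ij}<\infty}\{0,1,\dots,m_{ij}-2\}.
\]
The \emph{unfolding} of $M$ is the graph with vertex set $I\times\Lambda$ in which
$(i,L)$ and $(j,L')$, for $i\ne j$, are joined by
\begin{itemize}
\item one edge, if $m_{ij}=3$ and $L=L'$;
\item two edges, if $m_{ij}=\infty$ and $L=L'$;
\item one edge, if $4\leq m_{ij}<\infty$ and $L,L'$ differ by one in the coordinate
$\{i,j\}$ and agree in all other coordinates.
\end{itemize}
There are no other edges. Let $\widetilde A$ be the Artin group of this graph. If
$m_{ij}<\infty$, the vertices over $i$ and $j$ span a disjoint union of Dynkin diagrams
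of type $A_{m_{ij}-1}$, which have Coxeter number $m_{ij}$. So, as in~\cite{Cr}, there is
a homomorphism
\[
\varphi:A_M\to\widetilde A,\qquad \sigma_i\mapsto\prod_{L\in\Lambda}\sigma_{(i,L)}.
\]
The factors of each product commute.

\begin{thm}[OpenAI~\cite{OAI}]\label{t:oai}
Enlarge $M$ by two vertices $f$ and $o$, each having label $3$ with every other vertex.
Let $Z$ be the zigzag algebra over $\C$ of the unfolding of the enlarged matrix. If
$a\in A_M$ and $\varphi(a)P_{(f,L)}$ is homotopy equivalent to $P_{(f,L)}$ for every
$L\in\Lambda$, then $a=1$.
\end{thm}

This is the case $X=\varnothing$ of the equality $H(S,1)=A_X$ in~\cite[\S1.2]{OAI}. In
\cite[\S2]{OAI} the algebra is constructed, following Heng and Licata~\cite{HL}, from a
product of Temperley--Lieb categories whose simple objects are indexed by $\Lambda$. It
has a symmetric trace pairing opposite arrow spaces perfectly, and a choice of dual
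bases identifies it with $Z$. The theorem has the following immediate consequence.

\begin{cor}\label{c:unfold}
The homomorphism $\varphi$ is injective.
\end{cor}

\subsection{Faithfulness}

We first show that a word which fixes the simple objects of a subquiver cannot move
any framing object.

\begin{lem}\label{l:frame}
Let $(Q,W)$ have vertex set $I$, and let $J\subseteq I$. Suppose that $g$ is a word in
the generators indexed by $J$ which fixes $S_j$ for all $j\in J$. Then $g$ fixes $S_i$
for all $i\in I$.
\end{lem}

\begin{proof}
Let $i\notin J$ and put $X=gS_i$. A twist $F_j^{\pm1}$ changes an object by a direct sum
of shifts of $S_j$, so it does not change the components of its cohomology at the other
vertices. Hence all composition factors of the modules $H^n(X)$ are indexed by $J$,
apart from a single copy of $S_i$ in $H^0(X)$. For $j\in J$ and $n\leq0$, applying
$g^{-1}$ gives
\[
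\Hom(S_j,X[n])\cong\Hom(S_j,S_i[n])=0,\qquad \Hom(X,S_j[n])\cong\Hom(S_i,S_j[n])=0.
\]
Let $p\leq0\leq q$ be the lowest and highest degrees in which $X$ has cohomology. Then
$\Hom(S_j,H^p(X))=0$ and $\Hom(H^q(X),S_j)=0$ for all $j\in J$. It follows that $p=q=0$,
and that the socle and the top of the module $X$ are both $S_i$. As $S_i$ occurs only
once in $X$, we have $X\cong S_i$.
\end{proof}

Theorem~\ref{t:oai} involves at most double edges. The next lemma will let us remove
excess arrows one at a time.

\begin{lem}\label{l:subdivide}
Let $Q$ be a quiver with at least three arrows $x\to y$. Form $Q'$ by replacing one of
them with a path $x\to u\to y$ through a new vertex $u$. Then
\[
\psi(\sigma_x)=\sigma_u^{-1}\sigma_x\sigma_u,\qquad \psi(\sigma_i)=\sigma_i\quad(i\neq x)
\]
defines an injective homomorphism $\psi:A_Q\to A_{Q'}$.
\end{lem}

\begin{proof}
We have $m_{xy}=\infty$ for both quivers, so both groups split as in~\eqref{e:amalgam}.
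Put $U=I\setminus\{x,y\}$. The amalgamated subgroups are $A_U$ and $A_{U\cup\{u\}}$.
Since $\sigma_u$ commutes with $A_U$, we can define $\psi$ to be the inclusion on
$A_{I\setminus\{x\}}$, and the inclusion followed by conjugation by $\sigma_u$ on
$A_{I\setminus\{y\}}$. These maps are injective, and send each factor of $A_Q$ into the
corresponding factor of $A_{Q'}$. By~\eqref{e:vdl}, and because
$\sigma_u\in A_{U\cup\{u\}}$, an element of either factor is sent into $A_{U\cup\{u\}}$
only if it lies in $A_U$. So $\psi$ takes reduced words in the first amalgam to reduced
words in the second, and is injective.
\end{proof}

\begin{prop}\label{p:acyclic}
Let $Q$ be an acyclic quiver. A word $g$ which fixes every simple object of $\D(Q)$ is
trivial in $A_Q$.
\end{prop}

\begin{proof}
We use induction on $e(Q)=\sum_{\{i,j\}}[\,|b_{ij}|-2\,]_+$.

Suppose that $e(Q)=0$. Form an acyclic quiver $\widehat Q$ by adding vertices $f,o$, an
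arrow $f\to o$, and arrows $i\to f$ and $i\to o$ for all $i\in I$. The set $\Lambda$ has
one element, so the algebra $Z$ of Theorem~\ref{t:oai} is the zigzag algebra of the
underlying graph of $\widehat Q$. By (G4) and Lemma~\ref{l:frame}, $g$ fixes $S_f$ in
$\D(\widehat Q)$. We have to transfer this information to $Z$.

Let $S$ be the direct sum of the simple objects of $\D(\widehat Q)$. Since $\widehat Q$ is
acyclic, $\Gamma_{\widehat Q,0}$ is finite-dimensional in each degree. It has an extra
weight grading, preserved by the differential, in which the generators of degrees $0$
and $-1$ have weight one and the loops have weight two. The dual basis elements of
$\Hom^*(S,S)$ have degrees $1$, $2$ and $3$, and weights $1$, $1$ and $2$, respectively.
By weight, the only nonzero products of these elements are the pairings between degrees
one and two. These pairings are perfect by the Calabi--Yau property, and the trace is
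symmetric on them, the Koszul sign being $(-1)^{1\cdot2}=1$. Thus $\Hom^*(S,S)\cong Z$,
with a second grading, by \emph{degree}: the two arrows of an edge have degrees one and
two, and the loops have degree three. In a strictly unital minimal $A_\infty$-model
respecting weights, all higher products vanish, since they take values in weight at
least three. Therefore $\D(\widehat Q)$ is equivalent to the perfect derived category
$\operatorname{per}Z$, where $Z$ is graded by degree and has zero differential. Under
this equivalence $S_i$ corresponds to $P_i$.

The twists also act on bounded complexes of projective $Z$-modules which are bigraded by
length and degree. Let $C$ be a minimal complex representing $gP_f$ in this bigraded
homotopy category; thus its differential has image in the radical. Forgetting the length
and adding the degree to the cohomological degree defines a functor $\Tot$ to
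$\operatorname{per}Z$. It intertwines the twists on objects, by the cone formulas. Hence
$\Tot C\cong P_f$. By minimality, the total number of indecomposable summands in the terms
of $C$ is the dimension of the cohomology of $\Tot C\otimes_ZZ/\rad Z$, and so it is one.
Twists at vertices of $Q$ do not change the $f$-component of the cohomology of
$-\otimes_ZZ/\rad Z$. So the single summand is $P_f$, with no shift. Forgetting the degree,
we conclude from Theorem~\ref{t:oai} that $g=1$ in $A_Q$.

Now suppose that there are at least three arrows $x\to y$, and let $Q'$ be as in
Lemma~\ref{l:subdivide}. It is acyclic and $e(Q')=e(Q)-1$. The quiver of $\mu_u(Q',0)$
contains $Q$ as a full subquiver, on which the potential vanishes because $Q$ is acyclic.
By (G4) and Lemma~\ref{l:frame}, $g$ fixes all simple objects of $\D(\mu_u(Q',0))$. The
only arrow of $Q'$ ending at $u$ is $x\to u$. So the equivalence (G3) carries the action
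of $g$ to the action of $\psi(g)$ on $\D(Q')$, and shows that $\psi(g)$ fixes $S_u$,
$F_u^{-1}S_x$, and $S_i$ for all $i\ne x,u$. As $\psi(g)$ fixes $S_u$, it commutes with
$F_u$, so it also fixes $S_x$. By induction $\psi(g)=1$ in $A_{Q'}$, and
Lemma~\ref{l:subdivide} gives $g=1$ in $A_Q$.
\end{proof}

\begin{thm}\label{t:faithful}
Let $Q$ be a mutation-acyclic quiver with a non-degenerate potential $W$. Then the
homomorphism $B_Q\to\Aut\D(Q,W)$ is injective.
\end{thm}

\begin{proof}
Mutate $(Q,W)$ until the quiver is acyclic; the potential is then zero. By
Proposition~\ref{p:invariance} and (G3), this changes the group and the category
compatibly, so we may assume that $Q$ is acyclic. The composite
$A_Q\to B_Q\to\Aut\D(Q)$ is injective by Proposition~\ref{p:acyclic}, and its first map
is surjective. Hence both maps are injective.
\end{proof}

This proves Theorem~A for quivers as well. The valued case is treated in
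Section~\ref{ss:cvectors}.

\begin{rmk}
The cluster braid group of an acyclic quiver $Q$ is generated by local twists which satisfy
the relations of $A_Q$, and it maps onto the spherical twist group~\cite[\S2]{KQ}. By
Proposition~\ref{p:acyclic}, all three groups coincide.
\end{rmk}

\section{Dual presentations}

\subsection{Hurwitz moves}

Let $M$ be any Coxeter matrix on $I=\{1,\dots,n\}$, and put $c=r_1\cdots r_n\in\Cox$.
Every Coxeter element has this form for some numbering. A \emph{factorization} of $c$ is
an $n$-tuple of reflections with product $c$; these are the shortest expressions of $c$
as a product of reflections. The \emph{dual Artin group} $A^\vee$ has a generator $[t]$ for
each reflection $t$ occurring in a factorization, and relations saying that
$[t_1]\cdots[t_n]$ is the same for all factorizations $(t_1,\dots,t_n)$.

A \emph{Hurwitz move} on a tuple of group elements replaces two adjacent entries $(a,b)$
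by $(aba^{-1},a)$ or by $(b,b^{-1}ab)$. These two moves are mutually inverse and preserve
the product. Igusa and Schiffler~\cite{IS} proved that any two factorizations of $c$ are
related by Hurwitz moves.

\begin{lem}\label{l:hurwitz}
Let $t\mapsto\hat t$ be a map from the reflections occurring in factorizations to a group,
such that $\hat t_1\cdots\hat t_n$ is the same for all factorizations. Then this map
commutes with Hurwitz moves. If $t$ precedes $t'$ in some factorization, then
\[
\widehat{tt't}=\hat t\,\hat t'\,\hat t^{-1},\qquad
\widehat{t'tt'}=\hat t'^{-1}\,\hat t\,\hat t',
\]
and if $tt'$ has finite order $m$, then
$\langle\hat t,\hat t'\rangle_m=\langle\hat t',\hat t\rangle_m$.
\end{lem}

\begin{proof}
Comparing two factorizations which differ by one move, and cancelling the common factors,
gives the first assertion. The move $(a,b)\mapsto(aba^{-1},a)$ shifts $a$ to the right
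without changing it. So we may assume that $t$ and $t'$ are adjacent, and the two formulas
follow. After $m$ applications of this move, the first entry of the pair is
$\langle a,b\rangle_{m+1}\langle a,b\rangle_m^{-1}$. This equals $a$ if and only if
$\langle a,b\rangle_m=\langle b,a\rangle_m$. It does so for $(t,t')$, and therefore for
$(\hat t,\hat t')$.
\end{proof}

Applying the lemma to $t\mapsto[t]$, we see that $\sigma_i\mapsto[r_i]$ defines a
homomorphism $A_M\to A^\vee$. This is the canonical homomorphism. It is surjective, because
all factorizations are related by Hurwitz moves.

\subsection{Lifting reflections}

A \emph{Hurwitz tuple} is a tuple in $A_M$ obtained from $(\sigma_1,\dots,\sigma_n)$ by
Hurwitz moves, and a \emph{Hurwitz element} is an entry of such a tuple. The following
statement is known to be equivalent to Theorem~C; see O'Brien~\cite{OB}, who also discusses
related criteria of Bessis and Resteghini. To prove it we use the correspondence between
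mutations of exceptional objects and spherical twists, an idea found in~\cite{ST,Br}.

\begin{prop}\label{p:lift}
Two Hurwitz elements with the same image in $\Cox$ are equal.
\end{prop}

\begin{proof}
Suppose first that all labels lie in $\{2,3,\infty\}$. Let $Q$ be the quiver with zero, one
or two arrows $i\to j$ accordingly, for each $i<j$. Then $A_M=A_Q$, and $\Cox$ acts on the
Grothendieck group of $D^b(\C Q)$ by reflections for the symmetrized Euler form.

Let $\iota:D^b(\C Q)\to\D(Q)$ be restriction along the projection $\Gamma_{Q,0}\to\C Q$.
By~\cite[Lemma 4.4]{Ke},
\[
\Hom(\iota X,\iota Y[l])\cong\Hom(X,Y[l])\oplus\Hom(Y,X[3-l])^*.
\]
The functor $\iota$ is faithful, because the projection has a section. Hence $\iota$ takes
exceptional objects to spherical objects, and it induces an isomorphism on $\Hom^*(X,Y)$
whenever $\Hom^*(Y,X)=0$.

The simple modules $(S_1,\dots,S_n)$ form an exceptional sequence in $D^b(\C Q)$: there are
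no graded morphisms from later terms to earlier ones. Mutation of exceptional
sequences~\cite{CB} replaces adjacent terms $(X,Y)$ by $(L_XY,X)$, where
$L_XY=\cone(\Hom^*(X,Y)\otimes X\to Y)$, or performs the inverse operation. By the previous
paragraph $\iota L_XY\cong F_{\iota X}\iota Y$, and so
\[
F_{\iota L_XY}\cong F_{\iota X}F_{\iota Y}F_{\iota X}^{-1}.
\]
Also, the class of $L_XY$ is the reflection of the class of $Y$ in the class of $X$. By
induction on the number of moves, for each Hurwitz element $q$ there is an exceptional object
$X$ such that $q$ acts on $\D(Q)$ as $F_{\iota X}$ and maps to the reflection in the class of $X$.

Let $q'$ be a second Hurwitz element, with object $X'$, and with the same image in $\Cox$.
Then the classes of $X$ and $X'$ agree up to sign. An exceptional object of $D^b(\C Q)$ is a
shift of an exceptional module. Such a module has an open orbit in its representation space,
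so it is determined by its dimension vector. Thus $X'$ is a shift of $X$, and $q$ and $q'$
act in the same way. Proposition~\ref{p:acyclic} gives $q=q'$.

Now let $M$ be arbitrary. Order the vertices $(i,L)$ of the unfolding first by $i$ and then
by any fixed order on $\Lambda$. The first part of the proof applies to $\widetilde A$ and its
Coxeter group $\widetilde\Cox$. Note that $\varphi$ induces a homomorphism
$\Cox\to\widetilde\Cox$.

The generators of $\widetilde A$ fall into $n$ consecutive blocks, with products
$\varphi(\sigma_1),\dots,\varphi(\sigma_n)$. Moving one block past the next by $|\Lambda|^2$
Hurwitz moves performs a single Hurwitz move on these products, and conjugates all entries
of one block by the same element. Hence, for each Hurwitz element $q\in A_M$, there are $i\in I$
and $h\in\widetilde A$ such that
\[
\varphi(q)=\prod_{L\in\Lambda}q_L,\qquad q_L=h\sigma_{(i,L)}h^{-1},
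\]
where the $q_L$ are pairwise commuting Hurwitz elements of $\widetilde A$.

Let $\alpha_{(i,L)}$ denote the simple roots of $\widetilde\Cox$, and let $w$ be the image of $h$.
The image of $\varphi(q)$ is the product of the reflections in the pairwise orthogonal roots
$w\alpha_{(i,L)}$, so its $(-1)$-eigenspace is their span. A root in this span has the form
$w\sum_Ln_L\alpha_{(i,L)}$ with $n_L\in\Z$, and has norm $2\sum_L n_L^2=2$. So it is one of the
$\pm w\alpha_{(i,L)}$. Consequently the image of $q$ in $\Cox$ determines the set of images of the
$q_L$ in $\widetilde\Cox$. By the first part, it determines the set of the $q_L$ themselves, and
therefore their product $\varphi(q)$. By Corollary~\ref{c:unfold}, it determines $q$.
\end{proof}

\begin{thm}\label{t:dual}
The canonical homomorphism $A_M\to A^\vee$ is an isomorphism.
\end{thm}

\begin{proof}
By the theorem of Igusa and Schiffler, every factorization is the image of a Hurwitz tuple. By
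Proposition~\ref{p:lift}, each reflection $t$ occurring in a factorization is the image of a
unique Hurwitz element $\hat t$. Thus $\hat t_1\cdots\hat t_n=\sigma_1\cdots\sigma_n$ for every
factorization, and $[t]\mapsto\hat t$ defines a homomorphism $A^\vee\to A_M$. It sends $[r_i]$ to
$\sigma_i$, so it is a left inverse of the canonical surjection.
\end{proof}

From now on $\hat t$ denotes this lift of $t$ to $A_M$. Lemma~\ref{l:hurwitz} applies to it.

\subsection{Mutation of roots}\label{ss:cvectors}

Let $Q_0=(b^0_{ij})$ be an acyclic valued quiver, numbered so that $b^0_{ij}\geq0$ for $i<j$.
On the real vector space with basis $\alpha_1,\dots,\alpha_n$, define a symmetric form and a
skew-symmetric form by
\[
(\alpha_i,\alpha_i)=2d_i,\qquad(\alpha_i,\alpha_j)=-d_i|b^0_{ij}|\quad(i\neq j),\qquad
\omega(\alpha_i,\alpha_j)=d_ib^0_{ij}.
\]
Write $r_\beta$ for the reflection in $\beta$ with respect to the symmetric form. The
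$r_{\alpha_i}$ are the Coxeter generators of the Coxeter group of $Q_0$~\cite[Proposition 3.13]{Kac}.

\begin{lem}\label{l:order}
If $r_\beta$ precedes $r_{\beta'}$ in a factorization of $c$, then
$\omega(\beta,\beta')=-(\beta,\beta')$.
\end{lem}

\begin{proof}
Put $E=\omega+(\,,\,)$. We must show that $E(\beta,\beta')=0$. This holds for the factorization
$(r_1,\dots,r_n)$, so it suffices to check that it is preserved by Hurwitz moves. If
$E(\beta,\beta')=0$, then $E(\beta',\beta)=2(\beta,\beta')$, and hence
\[
E(r_\beta\beta',\beta)=E(\beta',\beta)-2(\beta,\beta')=0,\qquad
E(\beta',r_{\beta'}\beta)=E(\beta',\beta)-2(\beta,\beta')=0.
\]
The conditions involving the other entries are preserved by linearity.
\end{proof}

Each sequence of mutations of $Q_0$ determines a valued quiver $(b_{ij})$ together with a basis
$\beta_1,\dots,\beta_n$ of \emph{$c$-vectors}. Initially $\beta_i=\alpha_i$. Speyer and
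Thomas~\cite{SpT} proved that the $c$-vectors are always real roots, and that the reflections
$r_{\beta_i}$, taken in a suitable order, form a factorization of $c$. If $\varepsilon$ is the
sign of the root $\beta_k$, then mutation at $k$ is given by
\begin{equation}\label{e:cvec}
\beta_k'=-\beta_k,\qquad\beta_i'=\beta_i+[\varepsilon b_{ki}]_+\beta_k\quad(i\neq k).
\end{equation}

\begin{lem}\label{l:roots}
At every stage we have $\omega(\beta_i,\beta_j)=d_ib_{ij}$ and $(\beta_i,\beta_i)=2d_i$, and
$|(\beta_i,\beta_j)|=d_i|b_{ij}|$ for $i\ne j$. Moreover, if $\varepsilon b_{ki}>0$
in~\eqref{e:cvec}, then $(\beta_i,\beta_k)<0$ and $\beta_i'=r_{\beta_k}\beta_i$.
\end{lem}

\begin{proof}
The formula for $\omega$ follows by induction from~\eqref{e:mutation} and~\eqref{e:cvec}, using
$d_i[-\varepsilon b_{ik}]_+=d_k[\varepsilon b_{ki}]_+$. Lemma~\ref{l:order} then gives the formula
for $|(\beta_i,\beta_j)|$ at every stage. Assume inductively that $(\beta_i,\beta_i)=2d_i$ for all
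$i$, and let $\varepsilon b_{ki}>0$. Both $(\beta_i,\beta_k)$ and
\[
(\beta_i',\beta_k)=(\beta_i,\beta_k)+2d_k|b_{ki}|
\]
have absolute value $d_k|b_{ki}|$. Hence $(\beta_i,\beta_k)=-d_k|b_{ki}|$, which gives
$\beta_i'=r_{\beta_k}\beta_i$. In particular, mutation preserves the norms.
\end{proof}

\begin{thm}\label{t:presentation}
Let $Q$ be mutation-equivalent to an acyclic valued quiver $Q_0$. Then the
surjection~\eqref{e:surj} is an isomorphism $A_{Q_0}\cong B_Q$.
\end{thm}

\begin{proof}
It suffices to show that the tuple $(\sigma_i)$ in $A_{Q_0}$ is $Q_0$-stable. Fix a sequence of
mutations, with matrix $(b_{ij})$ and $c$-vectors $\beta_i$, and put $g_i=\widehat{r_{\beta_i}}$.
For $i\ne j$, Lemma~\ref{l:roots} gives
\[
\frac{4(\beta_i,\beta_j)^2}{(\beta_i,\beta_i)(\beta_j,\beta_j)}=|b_{ij}b_{ji}|.
\]
If this number is $0$, $1$, $2$ or $3$, then $r_{\beta_i}r_{\beta_j}$ has order $2$, $3$, $4$ or $6$,
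respectively. By Lemma~\ref{l:hurwitz}, the tuple $g$ is admissible for $(b_{ij})$.

Let $g'$ be the corresponding tuple after one more mutation, at $k$. We claim that $g'$ is conjugate
to $\mu_kg$. We have $g_i'=g_i$ unless $\varepsilon b_{ki}>0$.

Suppose that $\varepsilon=-1$ and $i\to k$. Then $\omega(\beta_i,\beta_k)>0>(\beta_i,\beta_k)$. By
Lemma~\ref{l:order}, $r_{\beta_k}$ cannot precede $r_{\beta_i}$, so $r_{\beta_i}$ precedes
$r_{\beta_k}$. Lemmas~\ref{l:hurwitz} and~\ref{l:roots} give $g_i'=g_k^{-1}g_ig_k$. Thus $g'=\mu_kg$
when $\varepsilon=-1$.

Suppose that $\varepsilon=1$ and $k\to i$. In the same way $r_{\beta_k}$ precedes $r_{\beta_i}$, and
$g_i'=g_kg_ig_k^{-1}$. Since $g_k$ commutes with every $g_j$ for which $b_{jk}=0$, we get
$g_k^{-1}g'g_k=\mu_kg$ when $\varepsilon=1$.

This proves the claim. Initially $g=(\sigma_i)$, so every iterated mutation of $(\sigma_i)$ is
conjugate to an admissible tuple, and is therefore admissible.
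\end{proof}

The last sentence of Theorem~A follows, because $Q_0$ may be any acyclic member of the class and
the words $s_i'$ form a basis of the free group on the $s_i$.

\section{Closed surfaces}

In this section we prove Theorem~D. Its source is geometric. For a punctured surface with boundary,
two arcs of the dual graph which enclose just a puncture give commuting twists. This is the
relation behind the cone point in~\cite[\S3]{GM}; see also~\cite{BS,QZ2}. On a once-punctured
closed surface, no triangulation displays such a pair of arcs. We show that the relation still
holds for one potential, while it fails for another. The proof is purely algebraic.

\subsection{Two potentials}

Fix an ideal triangulation of a once-punctured closed oriented surface of genus $g\geq2$. It has
$6g-3$ arcs and $4g-2$ triangles, none of which is self-folded. Its quiver $Q$ has a vertex for each
arc and an arrow for each corner of a triangle, and has no loops or $2$-cycles.

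Put $N=12g-6$. Going once around the puncture, we meet the arcs in a cyclic order
$\gamma_1,\dots,\gamma_N$, with indices taken modulo $N$, and the arrows of $Q$ are the
$a_j:\gamma_j\to\gamma_{j+1}$. Let $\Delta_j$ be the triangle containing $a_j$. Each arc occurs twice
in the list; let $j^*\not\equiv j$ be the other index with $\gamma_{j^*}=\gamma_j$. The two arrows
starting at $\gamma_j$ are $a_j$ and $a_{j^*}$, and the second of these follows $a_{j-1}$ in its
triangle. In particular
\begin{equation}\label{e:labels}
\Delta_{j^*}=\Delta_{j-1}\neq\Delta_j.
\end{equation}
We compose paths from left to right. For $\lambda\in\{0,1\}$, let
\[
W_\lambda=\sum_{\Delta}(\text{the $3$-cycle of the triangle }\Delta)-\lambda\,a_1a_2\cdots a_N.
\]
Both potentials are non-degenerate: see Labardini-Fragoso~\cite{LF} for $W_1$, and Ladkani~\cite{La}
or Geiss, Labardini-Fragoso and Schr\"oer~\cite{GLS} for $W_0$. The Jacobian relations are
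\begin{equation}\label{e:jac}
a_{(j+1)^*}\,a_{j^*-1}=\lambda\pi_j,\qquad\text{where }\pi_j=a_{j+1}a_{j+2}\cdots a_{j+N-1}.
\end{equation}

\subsection{Uniserial modules}

For integers $p<q<p+N$, let $U_{p,q}$ be the representation with basis $v_{p+1},\dots,v_q$, where
$v_j$ lies at the vertex $\gamma_j$, and $v_ja_j=v_{j+1}$ for $j<q$. All other products of a basis
vector and an arrow are zero. Both sides of~\eqref{e:jac} act as zero, so $U_{p,q}$ is an object of
$\D(Q,W_\lambda)$ for each $\lambda$.

\begin{lem}\label{l:ext}
Let $p<q<r\leq p+N$, with $\Delta_q\notin\{\Delta_p,\Delta_r\}$. Put $U=U_{p,q}$ and $V=U_{q,r}$.
\begin{itemize}
\item[(a)] If $\Delta_p\neq\Delta_r$ then, for both values of $\lambda$, the space $\Hom^*(U,V)$ is
one-dimensional and lies in degree one.
\item[(b)] If $r=p+N$ and $\lambda=0$, then $\Hom^*(U,V)$ is one-dimensional in degrees one and two, and
zero in all other degrees.
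\item[(c)] If $r=p+N$ and $\lambda=1$, then $\Hom^*(U,V)=0$.
\end{itemize}
\end{lem}

\begin{proof}
By the Calabi--Yau property, it suffices to compute $\Hom$ and $\Ext^1$ in both directions, and this can
be done in the heart.

We begin with $\lambda=0$. Consider $X=U_{h,i}$ and $Y=U_{l,m}$, where the intervals $(h,i]$ and $(l,m]$ are
disjoint modulo $N$. Put $k=(h+1)^*$. We work over the quotient of $\C Q$ by the relations~\eqref{e:jac}. Let
$L_j$ be the quotient of the projective module at $\gamma_j$ by the submodule generated by $a_{j^*}$. The space
$\Hom(L_j,Y)$ has a basis consisting of $v_j$, if $j\in(l,m]$, and $v_m$, if $m\equiv j^*$. The projective
module at $\gamma_{h+1}$ maps onto $X$, with kernel $L_{i+1}\oplus L_{k+1}$ generated by $a_{h+1}\cdots a_i$ and
$a_k$. This gives an exact sequence
\[
0\to\Hom(X,Y)\to Y_{\gamma_{h+1}}\to\Hom(L_{i+1},Y)\oplus\Hom(L_{k+1},Y)\to\Ext^1(X,Y)\to0.
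\]
The space $Y_{\gamma_{h+1}}$ is spanned by $v_k$ if $k\in(l,m]$, and is zero otherwise. The vector $v_k$ is sent
to $(0,v_{k+1})$, where $v_{m+1}=0$. Hence $\Hom(X,Y)\neq0$ only if $m\equiv k$, and $\dim\Ext^1(X,Y)$ is the
number of the following conditions that hold:
\[
\text{(1) }l\equiv i,\qquad\text{(2) }m\equiv(i+1)^*,\qquad\text{(3) }l\equiv k,\qquad
\text{(4) }m\equiv(k+1)^*.
\]
By~\eqref{e:labels}, condition (2) implies $\Delta_m=\Delta_i$, and condition (3) implies $\Delta_l=\Delta_h$.
Both (4) and $m\equiv k$ imply $\Delta_m=\Delta_h$.

Take $(X,Y)=(V,U)$. Conditions (2) and (3) fail by hypothesis. Here $m=h=q$, so $m\equiv k$ would make $a_q$ a
loop, and (4) would make $a_q$ and $a_k$ a $2$-cycle. Thus $\Hom(V,U)=0$, and $\Ext^1(V,U)$ is one-dimensional
if $r=p+N$ and zero otherwise. When $r=p+N$ the roles of $U$ and $V$ are symmetric, and (b) follows.

Take $(X,Y)=(U,V)$, with $\Delta_p\ne\Delta_r$. Then $m\not\equiv k$, and only (1) holds. This proves (a) for
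$\lambda=0$. In case (a), an extension between $U$ and $V$ has dimension less than $N$, so every $\pi_j$ acts on it
as zero. The extensions are therefore the same for both values of $\lambda$, as are the homomorphisms. This
completes (a).

For (c), by symmetry it is enough to show that every exact sequence $0\to V\to E\to U\to0$ of representations
satisfying~\eqref{e:jac} with $\lambda=1$ splits. Suppose first that every $\pi_j$ acts on $E$ as zero. Then $E$ also
satisfies the relations for $\lambda=0$. If the sequence does not split, then by (b) $E$ is isomorphic to the
uniserial module with basis $v_{p+1},\dots,v_{p+N}$ and $v_ja_j=v_{j+1}$. But $\pi_p$ does not act as zero on this
module. So the sequence splits.

Suppose instead that some $\pi_j$ acts nontrivially. As $E$ is nilpotent of dimension $N$, it is uniserial. Let
$x\in E_{\gamma_{p+1}}$ lift $v_{p+1}\in U$. Then $x\pi_j$ is a nonzero multiple of $v_{p+N}$, which spans the socle.
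If $\dim U\geq2$, the first arrow of $\pi_j$ acts nontrivially on $v_{p+1}\in U$. If $\dim U=1$, the last arrow of $\pi_j$
takes an element of $V$ to $v_{p+N}$. In either case $j\equiv p$. Now $xa_{(p+1)^*}$ lies in $V$, so~\eqref{e:jac} gives
$x\pi_p\in Va_{p^*-1}$. This space is zero or is spanned by the basis vector with index congruent to $p^*$. Since
$p^*\not\equiv p$, it does not contain $v_{p+N}$, a contradiction.
\end{proof}

\subsection{Relations between functors}

\begin{lem}\label{l:polygon}
Colour the vertices of a polygon so that adjacent vertices have different colours and at least three colours occur.
Then the polygon has a triangulation in which each triangle has three different colours.
\end{lem}

\begin{proof}
If some colour occurs just once, join its vertex to all the others. Otherwise, since the colours do not merely
alternate, some vertex has two neighbours of different colours. Cut off the triangle formed by these three vertices.
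Every colour still occurs, and we finish by induction.
\end{proof}

\begin{thm}\label{t:counter}
There is a word in the generators $s_i$ which acts trivially on $\D(Q,W_1)$ and nontrivially on $\D(Q,W_0)$. It
represents a nontrivial element of the kernel of $B_Q\to\Aut\D(Q,W_1)$.
\end{thm}

\begin{proof}
Take a polygon with vertices $0,1,\dots,N-1$, and give the vertex $j$ the colour $\Delta_j$. Adjacent colours differ
by~\eqref{e:labels}, and there are $4g-2\geq6$ colours. Choose a triangulation as in Lemma~\ref{l:polygon}. For each of
its edges $p<q$ we define a word $w_{p,q}$, by setting
\[
w_{p,p+1}=s_{\gamma_{p+1}},\qquad w_{p,r}=w_{p,q}\,w_{q,r}\,w_{p,q}^{-1}
\]
for each triangle $p<q<r$. These words do not depend on $\lambda$.

We claim that $U_{p,q}$ is spherical and that $w_{p,q}$ acts as the twist at $U_{p,q}$, for both values of $\lambda$.
This is clear if $q=p+1$. For a triangle $p<q<r$, Lemma~\ref{l:ext}(a) shows that $F_{U_{p,q}}U_{q,r}$ is the
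non-split extension with submodule $U_{q,r}$ and quotient $U_{p,q}$. This is $U_{p,r}$, so the claim follows by
induction from (G2).

Put $U=U_{0,N-1}$ and $S=U_{N-1,N}=S_{\gamma_N}$, and consider the commutator of $w_{0,N-1}$ and $s_{\gamma_N}$. It acts
as the commutator of $F_U$ and $F_S$. For $\lambda=1$ this is trivial, by Lemma~\ref{l:ext}(c) and (G2).

Let $\lambda=0$, and suppose that $F_U$ and $F_S$ commute. Then $Y=F_SU$ satisfies $F_UY\cong F_SF_UU\cong Y[-2]$, so there
is a triangle
\[
\Hom^*(U,Y)\otimes U\to Y\to Y[-2].
\]
The second map is zero because $Y$ is spherical. So the indecomposable object $Y$ is a summand of a direct sum of shifts
of $U$, and hence is a shift of $U$. On the other hand, Lemma~\ref{l:ext}(b) gives a triangle
$S[-1]\oplus S[-2]\to U\to Y$. It shows that $H^0(Y)\neq0$ and $H^1(Y)\cong S$, a contradiction.

Finally, $B_Q$ acts on both categories by Proposition~\ref{p:action}. The commutator acts nontrivially on $\D(Q,W_0)$, so
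it is nontrivial in $B_Q$.
\end{proof}

\begin{rmk}
Some questions remain. Outside finite type, our finite presentation depends on a mutation sequence, as in
Example~\ref{ex:wild}. We have not given a list of relations attached to small subquivers, and in particular we have not
checked the list proposed for affine type in~\cite{HHLP}. Theorem~B is proved only over $\C$. Lastly, Theorems~B and~D do not
determine exactly which quivers with potential have a faithful action of $B_Q$. We do not know, for example, whether the
existence of a maximal green sequence is sufficient.
\end{rmk}

\end{document}
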